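\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Res}{\mathop{\mathrm{Res}}}
\begin{document}

{\large\bfseries Topological recursion and the classification of integrable hierarchies}

\medskip

The Airy and Bessel curves produce two tau-functions of the KdV hierarchy. We prove a converse to this link between topological recursion and integrability. Consider a hierarchy of evolution equations in $N$ fields that admits tau-functions, has a semisimple dispersionless limit, and has non-zero dispersion. We show that, up to changes of variables, it is obtained from $N$ copies of KdV by an explicit reciprocal transformation. No Hamiltonian structure is assumed. When the $N$ dispersion coefficients agree, the hierarchy is that of a spectral curve with a unique even bidifferential, and each branch point may be taken to be of Airy or Bessel type. We deduce that the Hamiltonian hierarchies of this kind come from cohomological field theories. For $N=1$, this proves the Hodge universality conjecture of Dubrovin, Liu, Yang and Zhang for all deformations with non-zero leading dispersion.

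\medskip
\hrule
\tableofcontents
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Topological recursion assigns to a spectral curve a family of multidifferentials, whose coefficients assemble into a partition function~\cite{EO}. The Airy curve gives the Kontsevich--Witten tau-function~\cite{Kon}. Do and Norbury showed that the Bessel curve gives the Br\'ezin--Gross--Witten tau-function, and identified these two curves as the local models for simple branch points~\cite{DN}. They remarked that the recursion accounts for the Virasoro constraints and the cut-and-join equation, but leaves the appearance of the KdV hierarchy unexplained.

Much is now known about the passage from spectral curves to integrable systems. The partition function of a curve with simple branch points is obtained from copies of the two basic tau-functions by a Gaussian operator~\cite{Eyn,DOSS,CN}. Operators of Givental type carry polynomial hierarchies to polynomial hierarchies~\cite{BPS}. We study the opposite direction, and ask whether the mere existence of tau-functions forces a hierarchy to come from a spectral curve.

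The classification of hierarchies with tau-functions is the programme of Dubrovin and Zhang~\cite{DZ}. Strong results are available if one also assumes a second Hamiltonian structure or Virasoro symmetries~\cite{DZ,DLZ,CPS}. Assuming only one Hamiltonian structure, Dubrovin, Liu, Yang and Zhang conjectured that every non-trivial tau-symmetric deformation of the scalar Riemann hierarchy is equivalent to the hierarchy governing Hodge integrals~\cite{DLYZ}. They supported this \emph{Hodge universality conjecture} by calculations in low order. Buryak and Rossi showed that the Hodge hierarchies have the predicted standard form~\cite{BR}, and Yang and Zagier proposed related conjectures for a wider class of scalar hierarchies~\cite{YZ}.

Our main result is Theorem~\ref{thm:main}. It holds for any number of fields and uses no Hamiltonian structure. Let $\partial=(\partial_a)$ be the flows and $\Omega=(\Omega_{ab})$ the two-point functions of $N$ uncoupled KdV hierarchies. For a constant symmetric matrix $s$, put
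\[
\widetilde\partial=(1-\Omega s)^{-1}\partial \qquad\text{and}\qquad \widetilde\Omega=(1-\Omega s)^{-1}\Omega .
\]
We prove that every hierarchy with the leading terms of KdV has this form for a unique $s$, up to a normal Miura transformation and a linear change of times. By Proposition~\ref{prop:criterion}, the condition on leading terms only concerns the dispersionless limit and one dispersion coefficient for each field. The entries of $s$ are Taylor coefficients of the bidifferential of a spectral curve. So the bidifferential encodes the hierarchy, and the function $y$ selects a solution. The Airy and Bessel curves give two solutions in the case $s=0$.

In Theorem~\ref{thm:cohft} we treat Hamiltonian deformations of the principal hierarchy of any semisimple cohomological field theory. If the leading dispersion is the standard one, then such a deformation is equivalent to the Dubrovin--Zhang hierarchy of a unique cohomological field theory. This is an analogue for integrable systems of Teleman's classification~\cite{Tel}. The scalar case is Corollary~\ref{cor:hodge}. The conjecture of~\cite{DLYZ} also asserts that a deformation whose leading dispersion coefficient vanishes is trivial, and we do not prove that assertion.

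The proof expands a tau-function in exponentials, as in Hirota's construction of solitons. Tau symmetry forces the coefficients of a first order deformation to be polynomial from the fourth term onwards. The poles of the second and third terms produce the bidifferential. The use of Fourier symbols and resonances goes back to Gelfand and Dickey~\cite{GD}, Zakharov and Schulman~\cite{ZS}, and Sanders and Wang~\cite{SW}. The transformation above is a tree-level form of the deformation formula of Buryak, Posthuma and Shadrin~\cite{BPS}, and is related to the bilinear deformations of Smirnov and Zamolodchikov~\cite{SZ}. The new point is that there are no other deformations.

\section{Hierarchies and spectral curves}

\subsection{Hierarchies with tau-functions}

Fix $N\ge1$. We use indices $a=(\alpha,\mu)$ and $b=(\beta,\nu)$, consisting of a \emph{colour} in $\{1,\ldots,N\}$ and a positive odd integer. Write $|a|=\mu$ and $[\alpha]=(\alpha,1)$. An index $e$ denotes the sum over the indices $[1],\ldots,[N]$.

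Let $\A$ be the ring of formal power series over $\C$ in variables $u^\alpha_j$ for $j\ge0$, and put $u^\alpha=u^\alpha_0$. Give $u^\alpha_j$ the \emph{weight} $j+2$, and let $\partial$ be the derivation with $\partial u^\alpha_j=u^\alpha_{j+1}$. A \emph{hierarchy} is a symmetric matrix $\Omega=(\Omega_{ab})$ of elements of $\A$ without constant term, subject to two conditions.
\begin{itemize}
\item {\bf Normalisation.} We have $\Omega_{e[\alpha]}=u^\alpha$.
\item {\bf Tau symmetry.} Let $\partial_a$ be the continuous derivation that commutes with $\partial$ and satisfies $\partial_au^\alpha=\partial\,\Omega_{[\alpha]a}$. Then $\partial_c\Omega_{ab}$ is symmetric in $a,b,c$.
\end{itemize}
It follows that the flows $\partial_a$ commute and that $\partial_e=\partial$. We call $e^F$ a \emph{tau-function} if $F$ is a function of times $T^a$ and
\[
\frac{\partial^2F}{\partial T^a\partial T^b}=\Omega_{ab}\qquad\text{at}\qquad u^\alpha_j=\Big(\frac{\partial}{\partial T^e}\Big)^{j+1}\frac{\partial F}{\partial T^{[\alpha]}} .
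\]
The \emph{dispersionless limit} is obtained by setting $u^\alpha_j=0$ for all $j\ge1$. The customary parameter $\varepsilon$ is recovered by attaching $\varepsilon^j$ to $u^\alpha_j$.

The basic example with $N=1$ is the KdV hierarchy. Here $\Omega^{\rm KdV}_{\mu\nu}$ is a homogeneous polynomial of weight $\mu+\nu$ with linear term $u_{\mu+\nu-2}$, and $\Omega^{\rm KdV}_{13}=u_2+6u^2$. For non-zero constants $\theta_1,\ldots,\theta_N$, define the uncoupled hierarchy
\[
\Omega^\theta_{ab}=\delta_{\alpha\beta}\,\theta_\alpha\,\Omega^{\rm KdV}_{\mu\nu}(u^\alpha/\theta_\alpha).
\]
A hierarchy has \emph{KdV type $\theta$} if each $\Omega_{ab}-\Omega^\theta_{ab}$ contains only terms of weight greater than $|a|+|b|$. A common factor in the $\theta_\alpha$ can be removed by rescaling $F$. We write $\theta=1$ if all $\theta_\alpha$ equal $1$.

\subsection{Three transformations}

Start with a hierarchy of KdV type. Each of the following rules defines new derivations $\widetilde\partial_a$ and new elements $\widetilde\Omega_{ab}$ of $\A$. All sums converge in the weight filtration.
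\begin{itemize}
\item {\bf Normal Miura transformation.} For $P\in\A$ without constant term, put $\widetilde\partial_a=\partial_a$ and $\widetilde\Omega_{ab}=\Omega_{ab}+\partial_a\partial_bP$.
\item {\bf Linear change of times.} For a constant matrix $L$ with $L_a^b=\delta_a^b$ whenever $|b|\le|a|$, put $\widetilde\partial_a=\sum_bL_a^b\partial_b$ and $\widetilde\Omega=L\Omega L^{T}$. We call $L$ \emph{spatial} if $\widetilde\partial_e=\partial_e$.
\item {\bf Reciprocal transformation.} For a constant symmetric matrix $s=(s^{ab})$, put $M=(1-\Omega s)^{-1}$, $\widetilde\partial_a=\sum_bM_a^b\partial_b$ and $\widetilde\Omega=M\Omega$.
\end{itemize}
In each case the $\widetilde\partial_a$ commute and $\widetilde\partial_c\widetilde\Omega_{ab}$ is symmetric. For the third rule, this follows from tau symmetry and the identities
\[
\partial_cM=M(\partial_c\Omega)sM\qquad\text{and}\qquad \partial_c\widetilde\Omega=M(\partial_c\Omega)M^T.
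\]
The elements $\widetilde\partial_e^{\,j}\widetilde\Omega_{e[\alpha]}$ agree with $u^\alpha_j$ modulo higher weight, so they are coordinates on $\A$. In these coordinates, $\widetilde\Omega$ is again a hierarchy of KdV type $\theta$. A normal Miura transformation replaces $F$ by $F+P$ and does not change the dispersionless limit.

We give $s^{ab}$ the weight $|a|+|b|$ and $L_a^b$ the weight $|b|-|a|$. A parameter of weight $m$ first affects $\Omega_{ab}$ in weight $|a|+|b|+m$. There it enters linearly, through its first order action on $\Omega^\theta$.

\subsection{The hierarchy of a spectral curve}

A \emph{local spectral curve} consists of $N$ formal discs, each with a coordinate $z$ and $x=\frac12z^2$, together with the following data.
\begin{itemize}
\item A Laurent series $y$ on each disc. Its odd part has a simple zero (an \emph{Airy point}) or a simple pole (a \emph{Bessel point}).
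\item A symmetric bidifferential, given on the product of discs $\alpha$ and $\beta$ by
\[
B=\Big[\frac{\delta_{\alpha\beta}}{(z-z')^2}+\sum_{i,j\ge0}B^{\alpha\beta}_{ij}z^iz'^j\Big]\dd z\,\dd z' .
\]
\end{itemize}
Only the coefficients with $i,j$ even affect the partition function. We assume that the others vanish, and call such $B$ \emph{even}.

Let $\dd\xi_a$ be the residue of $z'^{-\mu}B(\,\cdot\,,z')$ at the centre of disc $\alpha$. For $2g-2+n>0$, expand the correlation differentials as $\omega_{g,n}=\sum U_{g,n}(a_1,\ldots,a_n)\,\dd\xi_{a_1}\cdots\dd\xi_{a_n}$, and put
\[
Z=\exp\Big[\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\sum U_{g,n}(a_1,\ldots,a_n)\,p_{a_1}\cdots p_{a_n}\Big],\qquad T^a=\frac{2^{1-\mu}}{\mu}\,p_a .
\]
We use the decomposition proved in~\cite{Eyn,DOSS} for Airy points and in~\cite{CN} in the presence of Bessel points. Up to a factor independent of the times,
\begin{equation}\label{eq:gauss}
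Z=\exp\Big[\frac12\sum_{a,b}s^{ab}\frac{\partial^2}{\partial T^a\partial T^b}\Big]\prod_\alpha Z_\alpha,
\qquad s^{ab}=\frac{2^{2-\mu-\nu}}{\mu\nu}B^{\alpha\beta}_{\mu-1,\nu-1}.
\end{equation}
Here $Z_\alpha$ is the partition function of disc $\alpha$ with $B=\dd z\,\dd z'/(z-z')^2$. It is the Kontsevich--Witten or Br\'ezin--Gross--Witten tau-function with shifted times, and hence a KdV tau-function~\cite{Kon,DN}.

\begin{proposition}\label{prop:TR}
There is a hierarchy $\Omega^B$, independent of $y$, for which $Z$ is a tau-function. It is obtained from $\Omega^\theta$ with $\theta=1$ by the reciprocal transformation $s$ of~\eqref{eq:gauss}, followed by a normal Miura transformation.
\end{proposition}

\begin{proof}
Put $F=\sum\log Z_\alpha\in\hbar\,\C[T][[\hbar]]$ and write $F_a=\partial F/\partial T^a$. A monomial of weight $w$ evaluated on $F$ is $O(\hbar^{w/3})$, so every element of $\A$ can be evaluated on $F$. Define $T$ in terms of $\widetilde T$ by $T^a=\widetilde T^a+\sum s^{ab}F_b(T)$. The stationary phase form of Wick's theorem applied to~\eqref{eq:gauss} gives
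\[
\log Z(\widetilde T)=F(T)-\frac12\sum s^{ab}F_a(T)F_b(T)+P(u(T)).
\]
Here $P$ is $-\frac12\log\det(1-s\Omega)$ plus a sum over connected graphs with vertices of valence at least three. The edges carry $(1-s\Omega)^{-1}s$ and the vertices carry $\partial_{a_1}\cdots\partial_{a_{n-2}}\Omega_{a_{n-1}a_n}$. Each edge contributes weight at least two, so $P\in\A$, and $P$ does not depend on $y$.

By the chain rule, $\partial/\partial\widetilde T^a=\sum M_a^b\,\partial/\partial T^b$. The first two terms above have gradient $F_a(T)$ with respect to $\widetilde T$, and hence Hessian $M\Omega$. The result follows.
\end{proof}

\section{Deformations of the KdV hierarchy}

Let $\eta^2=0$. A \emph{deformation of weight $m\ge1$} is a hierarchy $\Omega^\theta+\eta D$ over $\C[\eta]$, where $D_{ab}$ is homogeneous of weight $|a|+|b|+m$. These deformations form a vector space, which we determine in this section.

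\subsection{Dispersion relations}

Let $\Omega$ be a hierarchy over $\C$ or $\C[\eta]$ whose dispersionless limit agrees with that of $\Omega^\theta$ modulo terms of higher weight. Substitute a wave $u=v\,e^{kX}$, where $\partial=\partial/\partial X$, into the linearised flows. This gives commuting $N\times N$ matrices of power series in $k$. The matrix of $\partial_{[\alpha]}$ is $k$ times a matrix that reduces at $k=0$ to the projection onto the $\alpha$th coordinate.

Hence there is a basis of common eigenvectors $v^\gamma(k)$, which reduces to the standard basis at $k=0$. Normalise each of them to have entries with sum $1$. The eigenvalues $\lambda_a^\gamma(k)$ are the \emph{dispersion relations}. They satisfy $\lambda_e^\gamma=k$, and for $\Omega^\theta$ we have $\lambda_a^\gamma=\delta_{\alpha\gamma}k^\mu$. They are unchanged by normal Miura and reciprocal transformations.

Let $Q_b^{\gamma\gamma'}(k)$ be the polarised quadratic part of $\Omega_{eb}$, evaluated on the waves $v^\gamma(k)e^{kX}$ and $v^{\gamma'}(-k)e^{-kX}$.

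\begin{lemma}\label{lem:disp}
\leavevmode
\begin{enumerate}
\item[(i)] The dispersion relations determine the linear terms of $\Omega$.
\item[(ii)] Each $\lambda_a^\gamma$ is an odd function of $k$.
\item[(iii)] We have $Q_b^{\gamma\gamma'}=0$ for $\gamma\ne\gamma'$, and $(\lambda_a^\gamma)'\,Q_b^{\gamma\gamma}=(\lambda_b^\gamma)'\,Q_a^{\gamma\gamma}$ for $|a|,|b|\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_{ab}$ be the linear part of $\Omega_{ab}$ evaluated on $v^\gamma$. Then $\lambda_c^\gamma\ell_{ab}$ is symmetric and $\ell_{ee}=1$, so $\ell_{ab}=\lambda_a^\gamma\lambda_b^\gamma/k^2$. The entries of $v^\gamma$ are the $\ell_{e[\alpha]}$, and (i) follows.

Now evaluate the quadratic part of
\[
\partial_a\Omega_{eb}=\partial\,\Omega_{ab}=\partial_b\Omega_{ea}
\]
on the waves $v^\gamma(k)e^{kX}$ and $v^{\gamma'}(k')e^{k'X}$, and put $K=k+k'$. The quadratic part of $\Omega_{eb}$ contributes to the left side with the factor $\lambda_a^\gamma(k)+\lambda_a^{\gamma'}(k')$. The linear part of $\Omega_{eb}$ contributes a multiple of $K$, since the flows are total derivatives. For $|b|\ge3$ it contributes a multiple of $K^2$, since $\Omega_{eb}$ then has no linear term without derivatives.

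At $K=0$ we obtain $(\lambda_a^\gamma(k)+\lambda_a^{\gamma'}(-k))\,Q_b^{\gamma\gamma'}=0$. Taking $\gamma'=\gamma$ and $b=(\gamma,3)$ gives (ii), because $Q_b^{\gamma\gamma}(0)=12/\theta_\gamma$. Taking $\gamma'\ne\gamma$ and $a=[\gamma]$ gives the first part of (iii). The second part is the coefficient of $K$ in $\partial_a\Omega_{eb}=\partial_b\Omega_{ea}$.
\end{proof}

\subsection{Soliton expansions}

An element $G$ of the algebra $\cS$ assigns a rational function $G_n(k_1,\ldots,k_n)$ to each list of colours $\alpha_1,\ldots,\alpha_n$, invariantly under simultaneous permutations. The product is
\[
(GH)(k_S)=\sum_{I\sqcup J=S}G(k_I)H(k_J).
\]
Let $\partial_a$ act on $\cS$ as multiplication by
\[
\pi_a=\sum_{\alpha_i=\alpha}k_i^\mu,\qquad\text{and write}\qquad K_\alpha=\pi_{[\alpha]},\qquad K=\pi_e=k_1+\cdots+k_n .
\]
These are commuting derivations. One should think of $G_n$ as the coefficient of a product of $n$ exponential waves.

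Let $P\in\A$ be a polynomial. Substitute for $u^\alpha$ the element of $\cS$ whose only non-zero component is $1$, on the single colour $\alpha$. The $n$th component $P^{(n)}$ of the result is the \emph{symbol} of the degree $n$ part of $P$. Every family of polynomials in $n$ coloured variables that is invariant under permutations is the symbol of a unique polynomial of degree $n$. Define
\[
\Delta_{ab}=\pi_a\pi_b-\delta_{\alpha\beta}K^{\mu+\nu-1}K_\alpha .
\]

\begin{lemma}\label{lem:solution}
Let $\Omega$ be a hierarchy over $\C$ or $\C[\eta]$ with polynomial entries and the same linear terms as $\Omega^\theta$. There is a unique $\Phi$ with $\Phi_0=0$ and $\Phi_1=k^{-2}$ such that $\partial_a\partial_b\Phi=\Omega_{ab}(U)$, where $U^\alpha=\partial_e\partial_{[\alpha]}\Phi$. For $n\ge2$, the product $\Delta_{ab}\Phi_n$ is the $n$th component of the non-linear part of $\Omega_{ab}$ evaluated at $U$.
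\end{lemma}

\begin{proof}
Suppose that the equations hold in components below $n$, where $n\ge2$. Let $E_{ab}$ be the $n$th component of $\Omega_{ab}(U)-\partial_a\partial_b\Phi$. Adding $g$ to $\Phi_n$ subtracts $\Delta_{ab}g$ from $E_{ab}$. So it suffices to show that $E_{ab}=\Delta_{ab}g$ for some $g$, which is then unique.

We have $E_{e[\alpha]}=0$. Differentiating the definition of $E_{ab}$ by $\partial_c$ and using tau symmetry shows that
\[
E_{abc}=\pi_cE_{ab}+\delta_{\alpha\beta}K^{\mu+\nu-1}E_{[\alpha]c}
\]
is symmetric in $a,b,c$. For $c$ of colour $\gamma$, the equation $E_{[\alpha]bc}=E_{[\alpha]cb}$ reads
\[
(\pi_c-\delta_{\alpha\gamma}K^{|c|})E_{[\alpha]b}=(\pi_b-\delta_{\alpha\beta}K^{|b|})E_{[\alpha]c}.
\]
Since $\pi_{(\alpha,3)}\ne K^3$, it follows that $E_{[\alpha]b}=(\pi_b-\delta_{\alpha\beta}K^{\nu})w_\alpha$ for some $w_\alpha$. The symmetry of $E_{[\alpha][\beta]}$ gives $K_\beta w_\alpha=K_\alpha w_\beta$, so $w_\alpha=K_\alpha g$ with $g=\sum w_\beta/K$.

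After adding $g$ to $\Phi_n$, we may therefore assume that all $E_{[\alpha]b}$ vanish. The equation $E_{abe}=E_{eba}$ then gives $KE_{ab}=0$.
\end{proof}

From now on, $\Phi$ and $U$ refer to $\Omega^\theta$. The equation for $\Omega^\theta_{[\alpha](\alpha,3)}$ shows that, on two variables of colour $\alpha$,
\begin{equation}\label{eq:phi2}
\Phi_2(k,k')=-\frac{4}{\theta_\alpha kk'(k+k')^2}\qquad\text{and}\qquad U_2^\alpha(k,k')=-\frac{4}{\theta_\alpha kk'} .
\end{equation}
Both vanish on variables of different colours. The symbol of the quadratic part of $\Omega^\theta_{ab}$ is $q_{ab}=\Delta_{ab}\Phi_2$.

\begin{lemma}\label{lem:gcd}
For fixed colours, the greatest common divisor of the polynomials $\Delta_{ab}$ divides
\begin{itemize}
\item $k_1k_2(k_1+k_2)^2$, if $n=2$ and the colours are equal;
\item $k_1k_2$, if $n=2$ and the colours are different;
\item the product of the $k_i+k_j$ over pairs of equal colour, if $n=3$;
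\item $1$, if $n\ge4$.
\end{itemize}
\end{lemma}

\begin{proof}
For $n=2$, use $\Delta_{[\alpha](\alpha,3)}=-3k_1k_2K^2$ and $\Delta_{[\alpha][\beta]}=k_1k_2$ respectively.

In general, consider a common zero. We have $\pi_a\pi_b=0$ for indices of different colours, so there is a colour $\alpha$ such that $\pi_b=0$ whenever $\beta\ne\alpha$. Then $K_\alpha=K$. The vanishing of $\Delta_{[\alpha]a}=K(\pi_a-K^\mu)$ and $\Delta_{aa}=\pi_a^2-K^{2\mu}$ gives $\pi_a=K^\mu$ for every $a$ of colour $\alpha$.

Adjoin $-K$ to the list $k_1,\ldots,k_n$ and give it colour $\alpha$. The entries of each colour now have vanishing odd power sums, so the non-zero ones cancel in pairs. Hence the common zero locus has dimension at most $(n+1)/2$, which is less than $n-1$ for $n\ge4$.

For $n=3$, any two-dimensional component is a plane $k_i+k_j=0$ with $\alpha_i=\alpha_j$. Such a plane occurs with multiplicity one in $\Delta_{[\alpha](\alpha,3)}=-3K\prod_{i<j}(k_i+k_j)$ if there is one colour. If there are two colours, it occurs with multiplicity one in $\Delta_{[\alpha][\beta]}=(k_1+k_2)k_3$.
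\end{proof}

\subsection{First order deformations}

\begin{theorem}\label{thm:linear}
Every deformation of weight $m$ is induced by a unique triple consisting of an infinitesimal reciprocal transformation, an infinitesimal spatial linear change of times and an infinitesimal normal Miura transformation, all of weight $m$.
\end{theorem}

\begin{proof}
We subtract induced deformations from $D$, in increasing order of polynomial degree, until nothing remains.

{\em Step 1: linear terms.} By homogeneity, the dispersion relations are $\delta_{\alpha\gamma}k^\mu+\eta\,C_a^\gamma k^{\mu+m}$, with $C_e^\gamma=0$. If $m$ is odd, then $C=0$ by Lemma~\ref{lem:disp}(ii). If $m$ is even, the spatial linear change
\[
\partial_a\mapsto\partial_a+\eta\sum_\gamma C_a^\gamma\,\partial_{(\gamma,\mu+m)}
\]
has the same dispersion relations, and we subtract it. By Lemma~\ref{lem:disp}(i), we may now assume that $D$ has no linear terms.

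Lemma~\ref{lem:solution} provides a solution $\Phi+\eta G$ with $G_0=G_1=0$. It depends linearly on $D$, and $G_n$ is homogeneous of degree $m-2n$. If $D$ has no terms of degree less than $n$, then $G$ has no components below $n$, and the next two equations are
\begin{align}
\Delta_{ab}G_n&=D^{(n)}_{ab},\label{eq:first}\\
\Delta_{ab}G_{n+1}&=D_{ab}^{(n+1)}+\sum_{\substack{i<j\\ \alpha_i=\alpha_j}}D^{(n)}_{ab}(k_i+k_j,\ldots)\,U_2^{\alpha_i}(k_i,k_j)+\sum_jq_{ab}(k_j,K-k_j)\,V^{\alpha_j}(\widehat{k_j}).\label{eq:next}
\end{align}
Here $V^\alpha=KK_\alpha G_n$ is the variation of $U^\alpha$, evaluated on the variables other than $k_j$. Both arguments of $q_{ab}$ carry the colour $\alpha_j$.

The transformations still available produce the following $G$.
\begin{itemize}
\item[(a)] A normal Miura transformation $P$ without linear terms gives $G=P(U)$. Its lowest component is an arbitrary invariant polynomial of the appropriate degree.
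\item[(b)] For $m\ge2$, the normal Miura transformation $P=u^\alpha_{m-2}$ gives
\[
G=P(U)-\Big(\sum_{\alpha_i=\alpha}k_i^m\Big)\Phi .
\]
The second term restores the condition $G_1=0$. It is allowed because it comes from a derivation of $\cS$ that commutes with every $\partial_a$. We have $G_2=(K^m-k^m-k'^m)\Phi_2$ on two variables of colour $\alpha$, and $G_2=0$ otherwise.
\item[(c)] A reciprocal transformation gives $G=\frac12\sum s^{ab}\,\partial_a\Phi\,\partial_b\Phi$, as in the proof of Proposition~\ref{prop:TR}. On variables of colours $\alpha,\beta$, we have $G_2=\sum_{\mu,\nu}s^{ab}k^{\mu-2}k'^{\nu-2}$.
\end{itemize}

{\em Step 2: quadratic terms.} Give $k,k'$ the colours $\alpha,\beta$. By~\eqref{eq:first} and Lemma~\ref{lem:gcd}, the function $G_2(k,k')$ has at most a simple pole at $k=0$. Its residue has the form $A^{\alpha\beta}k'^{m-3}$.

Apply~\eqref{eq:next} with $n=2$ and colours $\alpha,\beta,\beta$. The right side has only simple poles along the planes $k_i=0$. By Lemma~\ref{lem:gcd}, the function $G_3$ has at most simple poles along these planes and the planes $k_i+k_j=0$, and no others. Take the residue at $k_1=0$ and cancel $\Delta_{ab}(k_2,k_3)$ to obtain
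\[
\Res_{k_1=0}G_3=A^{\alpha\beta}(k_2^{m-1}+k_3^{m-1})\,\Phi_2(k_2,k_3)-\delta_{\alpha\beta}\frac{4(k_2+k_3)}{\theta_\beta k_2k_3}\,G_2(k_2,k_3).
\]
The left side and the last term have at most simple poles along $k_2+k_3=0$, whereas $\Phi_2$ has a double pole. So $A^{\alpha\beta}=0$ if $m$ is odd.

If $m$ is even, subtract (c) with $s^{[\alpha](\beta,m-1)}=A^{\alpha\beta}$. This is consistent with the symmetry of $s$ when $m=2$, since then $G_2$ is a multiple of $1/kk'$ for $\alpha\ne\beta$. In either case, $G_2$ now has no poles at $k=0$ or $k'=0$.

It follows that $G_2$ is a polynomial for different colours. For equal colours, $K^2G_2$ is a symmetric polynomial of degree $m-2$, which vanishes if $m=1$. Write it in terms of $K$ and $kk'$. The polar part of $G_2$ is then a multiple of
\[
(kk')^{(m-2)/2}K^{-2}\quad\text{for $m$ even},\qquad (kk')^{(m-3)/2}K^{-1}\quad\text{for $m$ odd}.
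\]
The function in (b) is regular at $k=0$ and $k'=0$. Along $K=0$ it has a pole of order exactly two for even $m$, and exactly one for odd $m\ge3$. Subtract a multiple of it to make $G_2$ polynomial, and then use (a) to make $G_2$ zero.

{\em Step 3: cubic terms.} Now $G_3$ has at most simple poles, along the planes $k_i+k_j=0$ with $\alpha_i=\alpha_j$. For colours $\alpha,\alpha,\beta$, define
\[
r^{\alpha\beta}(k,k')=\big[(k_1+k_2)G_3\big]_{(k_1,k_2,k_3)=(k,-k,k')}\qquad\text{and}\qquad W^{\alpha\beta}=k'^2r^{\alpha\beta}.
\]
The function $r^{\alpha\beta}$ is even in $k$. It is a polynomial for $\alpha\ne\beta$, and $(k'^2-k^2)r^{\alpha\alpha}$ is a polynomial.

Apply~\eqref{eq:next} with $n=3$ and colours $\alpha,\alpha,\beta,\beta$. The $\Delta_{ab}$ have no common factor, so $G_4$ has at most simple poles along the hyperplanes $k_i=0$ and $k_i+k_j=0$, and no others. Only the terms $j=3,4$ of the last sum have a pole along $k_1+k_2=0$. Cancelling $\Delta_{ab}(k_3,k_4)$, we find that
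\[
\big[(k_1+k_2)G_4\big]_{k_1=-k_2=k}=\Phi_2(k_3,k_4)\big(W^{\alpha\beta}(k,k_3)+W^{\alpha\beta}(k,k_4)\big).
\]
The left side has at most a simple pole along $k_3+k_4=0$. Hence $W^{\alpha\beta}$ is odd in its second argument, and~\eqref{eq:phi2} gives
\[
\big[(k_1+k_2)(k_3+k_4)G_4\big]_{(k,-k,k',-k')}=\frac{4}{\theta_\beta k'^2}\frac{\partial W^{\alpha\beta}}{\partial k'}(k,k').
\]
The left side is invariant under the exchange of the two pairs. Therefore
\begin{equation}\label{eq:bidiff}
\mathcal B^{\alpha\beta}(k,k')=\theta_\alpha k^2\,\frac{\partial W^{\alpha\beta}}{\partial k'}(k,k')\qquad\text{satisfies}\qquad \mathcal B^{\alpha\beta}(k,k')=\mathcal B^{\beta\alpha}(k',k).
\end{equation}

The function $\mathcal B^{\alpha\alpha}$ is homogeneous of degree $m-2$, and is the $k'$-derivative of a function with at most a simple pole at $k'=k$. So it equals $\sigma k^m/(k'-k)^2$ plus a function regular along the diagonal, for some constant $\sigma$. By symmetry, $\sigma(k^m-k'^m)/(k'-k)^2$ is regular along the diagonal, which forces $\sigma=0$. Thus $W^{\alpha\alpha}$ has no pole at $k'=k$, and by parity none at $k'=-k$.

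So every $r^{\alpha\beta}$ is a polynomial, even in $k$ and odd in $k'$. We may write
\begin{equation}\label{eq:r}
r^{\alpha\beta}=\frac4{\theta_\alpha}\sum_{\substack{\mu+\nu=m\\ \mu,\nu\ge3\text{ odd}}}\mu\,s^{ab}\,k^{\mu-3}k'^{\nu-2}.
\end{equation}
Then $\mathcal B^{\alpha\beta}=4\sum\mu\nu\,s^{ab}k^{\mu-1}k'^{\nu-1}$, and~\eqref{eq:bidiff} shows that $s$ is symmetric.

Consider (c) for this $s$. Its second component is a polynomial, which we cancel using (a). The third component of that correction has poles only along $k_i=0$. So the pole of the combination along $k_1+k_2=0$ comes from
\[
\sum s^{ab}(k_1^\mu+k_2^\mu)\,\Phi_2(k_1,k_2)\,k_3^{\nu-2},
\]
and its residue is exactly~\eqref{eq:r}. After subtracting this combination, $G_3$ is a polynomial, and we remove it using (a).

{\em Step 4: higher terms.} For $n\ge4$, equation~\eqref{eq:first} and Lemma~\ref{lem:gcd} show that the lowest non-zero component $G_n$ is a polynomial. We remove it using (a). Its degree is $m-2n$, so after finitely many steps we reach $D=0$.

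For uniqueness, suppose that a triple induces $D=0$. The dispersion relations show that the linear change is trivial, and then $G=0$ by Lemma~\ref{lem:solution}. The poles of $G_2$ at $k=0$ show that $s^{[\alpha]b}=0$. Its poles at $K=0$ show that $P$ has no linear terms. The residues~\eqref{eq:r} of $G_3$ then give $s=0$. Finally, $P(U)=0$ gives $P=0$.
\end{proof}

\section{Classification}

\subsection{Hierarchies of KdV type}

\begin{theorem}\label{thm:main}
Every hierarchy of KdV type $\theta$ is obtained from $\Omega^\theta$ by a reciprocal transformation $s$, followed by a spatial linear change of times $L$ and a normal Miura transformation $P$. The triple $(s,L,P)$ is unique, and every triple occurs.

In particular, every hierarchy of KdV type $\theta=1$ is obtained by a spatial linear change of times and a normal Miura transformation from $\Omega^B$, for a unique even bidifferential $B$. After the same changes, the partition function of $(x,y,B)$ is one of its tau-functions for every choice of $y$, with Airy or Bessel behaviour at each branch point.
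\end{theorem}

\begin{proof}
Let $\Omega$ be the given hierarchy. Suppose that the parameters of weight less than $m$ have been chosen, and that the resulting hierarchy $\Omega'$ agrees with $\Omega$ in weights less than $|a|+|b|+m$. Let $D_{ab}$ be the part of $\Omega_{ab}-\Omega'_{ab}$ of weight $|a|+|b|+m$.

Subtract the tau symmetry equations of the two hierarchies and take the lowest weight. This shows that $D$ is a deformation of weight $m$. By Theorem~\ref{thm:linear}, exactly one choice of the parameters of weight $m$ removes it. Induction on $m$ proves existence and uniqueness.

The second statement follows from Proposition~\ref{prop:TR}. Indeed, \eqref{eq:gauss} is a bijection between even bidifferentials and symmetric matrices, and linear changes of times commute with normal Miura transformations.
\end{proof}

The hypothesis of the theorem can be checked on very few terms.

\begin{proposition}\label{prop:criterion}
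Suppose that the dispersionless limit of a hierarchy agrees with that of $\Omega^\theta$ modulo terms of higher weight. If the coefficient of $u^\alpha_2$ in $\Omega_{[\alpha](\alpha,3)}$ is $1$ for each $\alpha$, then the hierarchy has KdV type $\theta$.
\end{proposition}

Any non-zero values of these coefficients can be normalised to $1$, by rescaling the flows and changing $\theta$.

\begin{proof}
Let $X_a$ be the part of $\partial_a$ of lowest weight. The $X_a$ commute, and $X_{[\alpha]}$ is the translation of the field $u^\alpha$ alone. Hence $X_au^\beta$ involves only the variables of colour $\beta$.

For $|a|=3$, a term $u^\beta_2$ in $X_au^\beta$ would give a term $k^2$ in $\lambda_a^\beta$, contrary to Lemma~\ref{lem:disp}(ii). It follows that $X_{(\beta,3)}u^\beta=u_3^\beta+12u^\beta u^\beta_1/\theta_\beta$.

So every $X_a$ restricts on each colour to a homogeneous polynomial symmetry of the KdV equation. It is classical that such a symmetry is a multiple of a KdV flow (see~\cite[Chapter~5]{Olv}). Each KdV flow has a non-zero dispersionless limit, so the hypothesis forces $X_a$ to be the corresponding flow of $\Omega^\theta$. This determines the leading terms of $\Omega_{eb}$. The equation $\partial\,\Omega_{ab}=\partial_a\Omega_{eb}$ determines the rest.
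\end{proof}

\subsection{Hamiltonian hierarchies}

Let $\Lambda$ be a semisimple cohomological field theory with unit. Index the idempotents by the colours, and let $1/\kappa_\alpha$ be their squared norms. Let $t^{\alpha,p}$ be the descendant times in this basis, and identify
\begin{equation}\label{eq:times}
\frac{\partial}{\partial t^{\alpha,p}}=\frac{\kappa_\alpha^p}{4^p(2p+1)!!}\,\partial_{(\alpha,2p+1)} .
\end{equation}
Call a hierarchy \emph{Hamiltonian} if there is a matrix differential operator $\mathcal P$ such that
\begin{equation}\label{eq:ham}
\frac{\partial u}{\partial t^{\alpha,p}}=\mathcal P\,\frac{\delta}{\delta u}\int h_{\alpha,p}\,\dd X\qquad\text{for all }\alpha\text{ and }p\ge0 .
\end{equation}
Here $h_{\alpha,p}$ is the two-point function for the flows $\partial_e$ and $\partial/\partial t^{\alpha,p+1}$. We will not need the Jacobi identity for $\mathcal P$.

We use the following known facts.
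\begin{itemize}
\item The partition function of $\Lambda$ is obtained from $N$ Kontsevich--Witten tau-functions by Givental's action of a matrix $R(z)$~\cite{Giv,Tel}. This action consists of a translation, a Gaussian operator and a linear change of times.
\item Its two-point functions form a Hamiltonian hierarchy $\Omega^\Lambda$, the \emph{Dubrovin--Zhang hierarchy}~\cite{DZ,BPS}.
\item The semisimple theories with unit and the same genus zero part as $\Lambda$ are the theories $\Lambda_\sigma$ with matrices $R(z)\exp\big(\sum_{\ell\text{ odd}}\sigma_\ell z^\ell\big)$, where each $\sigma_\ell$ is diagonal~\cite{Giv,Tel}. The extra factor inserts Hodge classes at the vertices of Givental's graph sum.
\end{itemize}
By the proof of Proposition~\ref{prop:TR}, each $\Omega^{\Lambda_\sigma}$ has KdV type $\theta=1$, and $\sigma_\ell$ is a parameter of weight $2\ell$.

\begin{theorem}\label{thm:cohft}
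Let $\Omega$ be a Hamiltonian hierarchy with the same dispersionless limit as $\Omega^\Lambda$. Suppose that the coefficient of $u_2^\alpha$ in $\Omega_{[\alpha](\alpha,3)}$ is $1$ for each $\alpha$, as it is for $\Omega^\Lambda$. Then $\Omega$ is obtained by a unique normal Miura transformation from $\Omega^{\Lambda_\sigma}$, for a unique $\sigma$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:criterion}, the hierarchy $\Omega$ has KdV type $\theta=1$.

We first extract a consequence of~\eqref{eq:ham}. Write $\lambda^\gamma_{\alpha,p}$ for the dispersion relations of $\partial/\partial t^{\alpha,p}$. The variational derivative in~\eqref{eq:ham} vanishes at $u=0$. By Lemma~\ref{lem:disp}(iii), its linearisation on the wave $v^\gamma$ is $(\lambda^\gamma_{\alpha,p+1})'$ times a covector that is independent of $\alpha$ and $p$. Hence, for any Hamiltonian hierarchy of KdV type,
\begin{equation}\label{eq:ratio}
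(\lambda^\alpha_{\alpha,p+1})'\big/\lambda^\alpha_{\alpha,p}\quad\text{is independent of }p.
\end{equation}

Suppose that a normal Miura transform of $\Omega^{\Lambda_\sigma}$ agrees with $\Omega$ in weights less than $|a|+|b|+m$. The difference in the next weight is a deformation $D$ with zero dispersionless limit. Decompose it using Theorem~\ref{thm:linear}. If $m$ is odd, then $D$ is induced by a normal Miura transformation, and we remove it. So let $m=2\ell$.

Use the flows $\partial_{\alpha,p}$ given by~\eqref{eq:times} with the factor $\kappa_\alpha^p$ omitted, which does not affect~\eqref{eq:ratio}. For these flows, the dispersionless two-point functions and the dispersion relations of KdV are
\[
\Omega^0_{pq}(u)=\frac{u^{p+q+1}}{p!\,q!\,(p+q+1)}\qquad\text{and}\qquad \lambda_p(k)=\frac{k^{2p+1}}{4^p(2p+1)!!}.
\]
Let the linear part of $D$ be $\partial_{\alpha,p}\mapsto\partial_{\alpha,p}+\eta\sum_\beta c^{\alpha\beta}_p\partial_{\beta,p+\ell}$. Let its reciprocal part have entries $s^{\alpha\beta}_{ij}$, where $i+j=\ell-1$. For $\alpha\ne\beta$, the dispersionless limit of $D$ is
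\[
c_p^{\alpha\beta}\,\Omega^0_{p+\ell,q}(u^\beta)+c_q^{\beta\alpha}\,\Omega^0_{p,q+\ell}(u^\alpha)+\sum_{i,j}s_{ij}^{\alpha\beta}\,\Omega^0_{pi}(u^\alpha)\,\Omega^0_{jq}(u^\beta).
\]
The monomials here are distinct, so all of these coefficients vanish. We may now fix a colour and omit it from the notation. Since the linear change is spatial, $c_0=0$.

Both hierarchies satisfy~\eqref{eq:ratio}, and $\lambda_{p+1}'=\frac k4\lambda_p$. So $(c_{p+1}-c_p)\lambda_{p+\ell}/\lambda_p$ is independent of $p$. It follows that, for some constant $C$,
\begin{equation}\label{eq:c}
c_p=C\big[(2p+1)(2p+3)\cdots(2p+2\ell+1)-(2\ell+1)!!\big].
\end{equation}
The diagonal dispersionless limit of $D$ vanishes precisely when the variation of $\Omega^0_{pq}$ equals $u^{p+q}/(p!\,q!)$ times the variation of $\Omega^0_{00}$. Put $\gamma_p=c_p/((p+1)\cdots(p+\ell))$. Then this says that
\[
\frac{\gamma_p+\gamma_q}{p+q+\ell+1}+\sum_{i+j=\ell-1}\frac{s_{ij}}{i!\,j!\,(p+i+1)(q+j+1)}
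\]
is independent of $p$ and $q$. By~\eqref{eq:c}, this is an identity of rational functions. Its residue at $p=-i-1$ gives
\[
s_{ij}=C\big[(2i+1)!!\,(2j+1)!!+(-1)^i(2\ell+1)!!\big].
\]

If $\ell$ is even, then $i$ and $j$ have opposite parity, and the symmetry of $s$ forces $C=0$. If $\ell$ is odd, then $D$ is determined modulo normal Miura transformations by one constant $C$ for each colour. By~\eqref{eq:c}, this constant vanishes exactly when $c_1$ does.

Now let $\ell$ be odd and vary the entry of $\sigma_\ell$ for the chosen colour. This preserves the agreement in lower weights. Up to a non-zero factor, it acts in weight $2\ell$ by $\partial_p\mapsto\partial_p+\eta\,\partial_{p+\ell}$ for all $p\ge0$, together with a reciprocal and a normal Miura transformation. The new wave number is $k+\eta\lambda_\ell$, so the dispersion relation of $\partial_1$ changes by
\[
\lambda_{\ell+1}-\lambda_1'\lambda_\ell=-(2\ell+2)\lambda_{\ell+1}\ne0 .
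\]
Hence there is a unique choice of $\sigma_\ell$ that makes $c_1$ vanish for every colour. With this choice, $D$ is induced by a unique normal Miura transformation. Induction on $m$ completes the proof.
\end{proof}

We finish with the scalar case. Following~\cite{DLYZ}, a \emph{tau-symmetric Hamiltonian deformation of the Riemann hierarchy} is a system
\[
\frac{\partial w}{\partial t_q}=\mathcal P\,\frac{\delta}{\delta w}\int h_q\,\dd X,\qquad \mathcal P=\partial+O(\varepsilon),\qquad h_q=\frac{w^{q+2}}{(q+2)!}+O(\varepsilon),
\]
in which each power of $\varepsilon$ accompanies one further derivative. One requires that $h_{-1}=w$, that $\partial/\partial t_0=\partial$, that each $\int h_p\,\dd X$ is conserved by every flow, and that $\partial h_{p-1}/\partial t_q=\partial h_{q-1}/\partial t_p$. We take the coefficients to be formal power series in $w$.

\begin{corollary}\label{cor:hodge}
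Consider such a deformation, and suppose that the coefficient of $\varepsilon^2w_{XX}$ in $h_0$ is non-zero at $w=0$. Rescale $\varepsilon$ so that this coefficient is $\frac1{12}$. Then the deformation is equivalent under a normal Miura transformation to the Hodge hierarchy of a point, for a unique choice of the Hodge parameters.
\end{corollary}

\begin{proof}
Set $\varepsilon=1$, and define two-point functions without constant term by $\partial\,\Omega_{pq}=\partial h_{p-1}/\partial t_q$. These form a Hamiltonian hierarchy with dispersionless limit $\Omega^0_{pq}$. Apply Theorem~\ref{thm:cohft} to the trivial theory $\Lambda=1$. The theories $\Lambda_\sigma$ are the exponentials of linear combinations of the odd Chern characters of the Hodge bundle, and their hierarchies are the Hodge hierarchies by definition.
\end{proof}

\begin{remark}
The Hamiltonian hypothesis cannot be dropped. For $N=1$, Theorem~\ref{thm:main} gives a family of hierarchies with parameters $s^{\mu\nu}$ depending on two indices, whereas the Hodge parameters depend on one. Topological recursion with an arbitrary even bidifferential accounts for the whole of the larger family.
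\end{remark}

\end{document}
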